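# Every smooth drop can splash, and so can a graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Coutand and Shkoller proved that the three-dimensional free-surface Euler equations form a splash singularity from some specially prepared domains. We prove that a splash can form from every smooth bounded domain, with the Taylor sign condition holding up to the singular time. Moreover, every smooth datum satisfying that condition can be made to splash arbitrarily soon, near any chosen boundary point, by a localized change of the velocity alone. The change is small in $C^\alpha\cap H^s$ for any given $\alpha<1/2$ and $s<2$. We also prove the conjecture of Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano that a two-dimensional irrotational gravity wave can start as a graph and end in a splash.

## 1. Results

Let $\Omega\subset\mathbb R^3$ be a bounded connected domain with smooth boundary and outer unit normal $N$. In Lagrangian variables the free-surface Euler equations are
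$$
(D\eta)^T\eta_{tt}+Dq=0,\quad \det D\eta=1,\qquad q|_{\partial\Omega}=0,\qquad (\eta,\eta_t)|_{t=0}=(\mathrm{id},u_0).\tag{1}
$$
The *Taylor sign condition* is $a:=-\partial_Nq>0$ on $\partial\Omega$. Call $u_0$ *admissible* if it is smooth on $\overline\Omega$, divergence free, and its pressure satisfies this condition at $t=0$. Admissible data have a unique smooth solution for a short time [8, 14].

We say that a solution **splashes at time $T$** if:

- it is smooth on $\overline\Omega\times[0,T]$, with $a>0$ on $\partial\Omega\times[0,T]$;
- $\eta(t)$ is injective on $\overline\Omega$ for $t<T$, and $\eta(T)$ identifies exactly one pair of points, both on $\partial\Omega$;
- near the contact point, the fluid consists of two strictly convex pieces on opposite sides of a common tangent plane, and these meet with nonzero relative normal velocity.

The final domain is then a splash domain in the sense of [9].

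### Previous results

Castro, Córdoba, Fefferman, Gancedo and Gómez-Serrano [3] constructed splash and splat singularities for two-dimensional water waves. Coutand and Shkoller [9] did so for (1), allowing vorticity. There are versions with surface tension [5], viscosity [6, 10] and magnetic fields [16]. To my knowledge, all these constructions choose the initial domain close to a self-touching one, and none allows it to be prescribed. Luo and Yang [17] recently constructed a different singularity, cavity collapse, with prescribed terminal outer geometry.

It is also known that a water wave which is initially a graph can turn over [7]. Conjecture 1.1 of [4] asserts that a single solution can start as a graph, turn over, and splash. That paper gives numerical evidence and a stability theorem aimed at a computer-assisted proof. I know of no earlier proof.

### New results

**Theorem 1.** Let $\Omega\subset\mathbb R^3$ be any smooth bounded connected domain, $u_0$ any admissible velocity, and $x_0\in\partial\Omega$. Let $\varepsilon>0$, $0<\alpha<1/2$ and $0\le s<2$. There is a divergence-free $u_1\in C^\infty(\overline\Omega)$, supported in $B(x_0,\varepsilon)$, with
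$$\|u_1\|_{C^\alpha}+\|u_1\|_{H^s}<\varepsilon,$$
such that $u_0+u_1$ is admissible and its solution splashes at a time $T<\varepsilon$, at a point of $B(x_0,\varepsilon)$.

**Corollary 2.** For every smooth bounded connected $\Omega\subset\mathbb R^3$, for example a ball, and every $T>0$, some admissible velocity on $\Omega$ produces a splash at time $T$.

Indeed, $u_0=(x_1,-x_2,0)$ is admissible by Hopf's lemma. Apply Theorem 1 and rescale time.

**Theorem 3.** For every gravity $g>0$ there is a real-analytic, periodic, irrotational solution of the two-dimensional deep-water wave equations on an interval $[0,T]$ with the following properties. Its surface is a graph at $t=0$, turns over before time $T$, and is embedded for $t<T$. At time $T$ it is a regular analytic curve that touches itself at exactly one point per period. Thus Conjecture 1.1 of [4] holds.

The exponents $\alpha=1/2$ and $s=2$ are critical for the scaling that preserves $a$. Theorem 1 is false for $s>5/2$ by the well-posedness theorem of [14]; I do not settle the range $2\le s\le5/2$. The perturbation $u_1$ has vorticity. The graph in Theorem 3 has a very steep, narrow trough. Splat singularities are not treated.

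To prove Theorem 1 we use two straight jets that are disjoint inside the fluid but whose axes cross outside it. Like the Mikado flows of [11], they form an exact solution with zero pressure, and they collide. This solution violates the Taylor condition. We restore that condition by a thin layer of weak vorticity (§4), and pass to an exact solution by estimates that stay uniform as $a\to0$ (§2). The proof of Theorem 3, in §6, is independent.

### Conventions

Put $\Omega_L=L\Omega$ for $L\ge1$, and $\mathbb H=\{x_3<0\}$. We write $\|\cdot\|_m$ for the $H^m$ norm and $\|\cdot\|_*$ for the norm dual to $\dot H^1_0$. Thus $\|h\|_*\lesssim\|h\|_{L^{6/5}}$.

The flat derivative and divergence are $D$ and $\operatorname{Div}$. Given $\eta$ with $\det D\eta=1$, put $\nabla w=Dw\,(D\eta)^{-1}$, and form $\operatorname{div}$, $\operatorname{curl}$, $\Delta$ from $\nabla$. The $\nabla_i$ commute, and Piola's identity gives $\operatorname{div}w=\operatorname{Div}((D\eta)^{-1}w)$.

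On $\Omega_L$ and $\mathbb H$, the Sobolev, interpolation and Moser product inequalities hold uniformly in $L$. Suppose $G$ is a uniformly positive symmetric matrix with bounded derivatives of all orders, $r\in\dot H^1_0$, and $\operatorname{Div}(GDr)=\operatorname{Div}B+h$. The energy estimate and local elliptic estimates, summed over unit balls, give
$$
\begin{aligned}
\|Dr\|_m&\lesssim\|B\|_m+\|h\|_{m-1}+\|h\|_*&&(m\ge1),\\
\|Dr\|_0+\|Dr\|_{W^{1,4}}&\lesssim\|h\|_*+\|h\|_{L^4}&&(B=0),
\end{aligned}\tag{2}
$$
again uniformly in $L$.

## 2. Stability with a small Taylor coefficient

The first estimate needs no quantitative lower bound on $a$. It uses Alinhac's good unknowns [2], in the Lagrangian form of [13].

**Lemma 4.** Let $(\eta,q)$ be a smooth solution of (1) on $\overline{\Omega_L}\times[0,T]$, with $T\le2$, and put $v=\eta_t$. Suppose
$$\|D\eta\|_{C^1}+\|Dv\|_{C^1}+\|Dq\|_{C^1}\le K,\qquad a>0,\qquad a_t\le Ka.$$
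Then for every $k\ge3$,
$$\|v\|_k+\|D\eta\|_{k-1}+\|Dq\|_{k-1}\le C(k,K,\Omega)\big(\|v(0)\|_k+L^{3/2}\big).$$

*Proof.* Put $A=(D\eta)^{-1}$ and $\mathcal E=\|v\|_k+\|D\eta\|_{k-1}$. Extend the normal of $\Omega$ to a smooth field of length at most one, and let $N$ be its rescaling to $\Omega_L$. The fields $Z_i=\partial_i-N_i\,N\cdot D$ are tangent to the boundary. Put $\nu=A^TN$.

*Pressure.* We have
$$-\operatorname{Div}(AA^TDq)=\operatorname{tr}(\nabla v)^2=\operatorname{div}(v\cdot\nabla v),$$
so $\|Dq\|_0\lesssim\|v\|_0$. For $2\le m\le k$, apply the $H^2$ estimate to $Z^\beta q$ with $|\beta|\le m-2$, and recover normal derivatives from the equation. Moser's inequality bounds the commutators, giving
$$\|Dq\|_{m-1}\lesssim\|Dq\|_{m-2}+\|D\eta\|_{m-1}+\|Dv\|_{m-2}.$$
By induction, $\|Dq\|_{k-1}\lesssim\mathcal E$.

*Tangential derivatives.* For $|\beta|=k$ put
$$\xi=Z^\beta\eta,\qquad V=Z^\beta v-\xi\cdot\nabla v,\qquad Q=Z^\beta q-\xi\cdot\nabla q.$$
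The identity $\partial A=-A(\partial D\eta)A$ and Moser's inequality give, for $f=v$ or $q$,
$$\|Z^\beta\nabla f-\nabla(Z^\beta f-\xi\cdot\nabla f)\|_0\lesssim\|Df\|_{k-1}+\|D\eta\|_{k-1}.$$
Hence
$$\|V_t+\nabla Q\|_0+\|\operatorname{div}V\|_0+\|Q\|_0\lesssim\mathcal E.$$
On the boundary, $Z^\beta q=0$ and $\nabla q=-a\nu$, so $Q=a\,\xi\cdot\nu$. Since $\nu_t=-(\nabla v)^T\nu$, we also have $V\cdot\nu=\partial_t(\xi\cdot\nu)$. Both identities are exact. Integration by parts gives
$$\frac d{dt}\Big(\|V\|_0^2+\int_{\partial\Omega_L}a(\xi\cdot\nu)^2\Big)\le C\mathcal E^2+\int_{\partial\Omega_L}a_t(\xi\cdot\nu)^2.$$

*Closing the estimate.* Let $\omega=\operatorname{curl}v$, so that $\omega_t=\omega\cdot\nabla v$. Define
$$E=\sum_{|\beta|=k}\Big(\|V\|_0^2+\int_{\partial\Omega_L}a(\xi\cdot\nu)^2\Big)+\|\omega\|_{k-1}^2+\|v\|_{k-1}^2+\|D\eta\|_{k-1}^2.$$
Then $E'\lesssim E+\mathcal E^2$.

For any vector field $w$, we have $\nabla w=\partial_Nw\otimes\nu+O(|Zw|)$ and $|\nu|\simeq|N|$. This gives the pointwise inequality
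$$|Dw|\lesssim|Zw|+|\operatorname{div}w|+|\operatorname{curl}w|$$
(compare [15]). Applying it in each derivative slot of $D^kv$ yields
$$\|v\|_k\lesssim\sum_{|\beta|=k}\|Z^\beta v\|_0+\|\omega\|_{k-1}+\|v\|_{k-1}+\|D\eta\|_{k-1}.$$
Thus $\mathcal E^2\lesssim E$. Since $E(0)\lesssim\|v(0)\|_k^2+L^3$, Gronwall's inequality finishes the proof. ∎

**Lemma 5.** Let $L$ be a fixed positive power of $1/\delta$. For small $\delta>0$, let $(\tilde\eta,\tilde q)$ be smooth on $\overline{\Omega_L}\times[0,2]$, with $\tilde\eta(0)=\mathrm{id}$ and $\tilde q=0$ on the boundary. Assume the following, with constants independent of $\delta$.

1. $D\tilde\eta$, $(D\tilde\eta)^{-1}$, $D\tilde q$ and each of their space-time derivatives are bounded. The field $\tilde u=\tilde\eta_t(0)$ is divergence free, and $|\tilde u|\lesssim L$.
2. The function $\tilde a=-\partial_N\tilde q$ satisfies $\tilde a\ge c\delta$ and $|\tilde a_t|\lesssim\delta$, with $c>0$.
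3. The residuals $f=(D\tilde\eta)^T\tilde\eta_{tt}+D\tilde q$ and $j=\det D\tilde\eta-1$ satisfy, for all $i,m$,
$$\|\partial_t^if\|_m+\|\partial_t^ij\|_m+\|\partial_t^ij\|_*\lesssim_{i,m}\delta^2.$$

Then, for small $\delta$, $\tilde u$ is admissible. Its solution is smooth, with $a>0$, on a closed interval $[0,T]\subset[0,2]$, where
$$\|\eta-\tilde\eta\|_4+\|\eta_t-\tilde\eta_t\|_4\le\delta^{3/2}.\tag{3}$$
The map $\eta(t)$ is injective on $\overline{\Omega_L}$ for $t<T$. Either $T=2$ or $\eta(T)$ is not injective.

*Proof.* Put $\xi=\eta-\tilde\eta$ and $r=q-\tilde q$. The initial pressure satisfies $\operatorname{Div}Dr=j_{tt}-\operatorname{Div}f$ at $t=0$. So $\|Dr(0)\|_3\lesssim\delta^2$, and $\tilde u$ is admissible. We now assume (3) on some time interval and improve it.

Following the form of the linearized equations in [15], set
$$J=\det D\tilde\eta,\qquad y=J(D\tilde\eta)^{-1}\xi,\qquad G=J^{-1}(D\tilde\eta)^TD\tilde\eta,$$
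$$b=-(D\tilde\eta)^{-T}D\tilde q,\qquad Q=r+\xi\cdot b.$$
Subtracting the equations gives
$$(D\tilde\eta)^T\xi_{tt}+DQ=(Db)^T\xi+H,\qquad H=-f-(D\xi)^T\big(\xi_{tt}+(D\tilde\eta)^{-T}f\big).$$
Expand $\det(D\tilde\eta+D\xi)=1$ and use Piola's identity. We obtain
$$Gy_{tt}+DQ=B_1y_t+B_0y+H,\qquad \operatorname{Div}y=h,\qquad Q|_{\partial\Omega_L}=\frac{\tilde a}{J}\,y\cdot N.\tag{4}$$
Here $h+j$ is a sum of quadratic and cubic terms in $D\xi$. Their coefficients, and the matrices $B_0,B_1$, are bounded with all derivatives.

*Step 1: the Taylor coefficient.* By (4),
$$\operatorname{Div}(G^{-1}Dr)=\operatorname{Div}\big(G^{-1}[B_1y_t+B_0y+H-D(\xi\cdot b)]\big)-h_{tt}.$$
A product of two $H^2$ functions lies in $H^2\cap L^{6/5}$. Therefore (2), (3) and (4) give
$$\|Dr\|_3+\|\xi_{tt}\|_3\lesssim\delta^{3/2}(1+\|\xi_{tt}\|_3),$$
and the last term can be absorbed. Differentiating the same equations once in time gives, in the same way,
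$$\|Dr_t\|_3+\|\xi_{ttt}\|_3\lesssim\delta^{3/2}(1+\|\xi_{ttt}\|_3).$$
So all four norms are $O(\delta^{3/2})$. It follows that $a\ge c\delta/2$ and $|a_t|\lesssim\delta$. Lemma 4 now applies with $K$ independent of $\delta$, and gives
$$\|D^k\xi\|_0+\|D^k\xi_t\|_0\lesssim_kL^{5/2}.$$

*Step 2: the $L^2$ estimate.* Let
$$E=\int_{\Omega_L}(Gy_t\cdot y_t+|y|^2)+\int_{\partial\Omega_L}\frac{\tilde a}J(y\cdot N)^2.$$
We have $\|H\|_0+\|h_t\|_0+\|h_t\|_*\lesssim\delta^2$. Multiplying (4) by $y_t$ and using assumption 2 gives
$$E'\lesssim E+\|H\|_0^2+\|Dr\|_0\|h_t\|_*+\|\xi\|_0\|h_t\|_0\lesssim E+\delta^{7/2}.$$
Since $E(0)=0$, we get $\|\xi\|_0+\|\xi_t\|_0\lesssim\delta^{7/4}$.

*Step 3: interpolation.* For a sufficiently large fixed $k$,
$$\|\xi\|_4+\|\xi_t\|_4\lesssim_k\delta^{\frac74(1-\frac4k)}L^{10/k}=o(\delta^{3/2}).$$
Thus (3) holds on the maximal interval $[0,T)\subset[0,2)$ on which a smooth injective solution with $a>0$ exists. By Lemma 4 this solution extends smoothly to $T$, with $a\ge c\delta/2$. If $T<2$ and $\eta(T)$ were injective, local existence would continue it. ∎

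## 3. Colliding jets in a half-space

Fix a smooth function $h$ on $[0,\infty)$ with $h(r)=1-4r^2$ for $r\le1/2$, $h<0$ on $(1/2,1)$, and $h=0$ for $r\ge1$. Require also that $\int h(r)\,r\,dr=0$ and that $h'$ has exactly one zero in $(0,1)$.

We use three families of parallel lines, with directions $d_j$ and labels $y=\ell_jx\in\Sigma_j$:
$$
\begin{aligned}
d_\pm&=(\mp1,0,1),&\ell_\pm x&=(x_1\pm x_3,\,x_2),&\Sigma_\pm&=\{\pm y_1>0\},\\
d_0&=(0,1,0),&\ell_0x&=(x_1,x_3),&\Sigma_0&=\{|y_1|<-y_2\}.
\end{aligned}
$$
The three sets $O_j=\overline{\mathbb H}\cap\ell_j^{-1}\Sigma_j$ are disjoint and cover $\mathbb H$ up to a null set.

A *jet* of family $j$ is a field $Vd_j$ on $\overline{\mathbb H}$, where $V=\lambda h(|\ell_jx-c|/r)$, $\lambda\neq0$, and the closed disc $\overline B(c,r)$ lies in $\Sigma_j$. Its *tube* is the preimage of that disc. A *jet field* $U$ is a finite sum of jets whose discs are disjoint within each family.

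For a jet field, $S=DU$ satisfies $S^2=0$. Hence
$$\eta^0(x,t)=x+tU(x)$$
has $\det D\eta^0=1$ and solves (1) on $\mathbb H$ with $q=0$.

The two *main jets* belong to the families $\pm$ and have discs $\overline B((\pm2,0),1)$. Choose their common amplitude $\lambda>0$ so that the maximum of $V-y_1$ on the $+$ disc is zero. This maximum is attained where $V>0$, and there $V$ has negative definite Hessian in $y$. It is therefore attained at a single point $y^*$. Put $x_\pm=(\pm y_1^*,y_2^*,0)$.

Call a jet field *colliding* if it contains the main jets and all its other jets in the families $\pm$ satisfy $|V|<|y_1|$ on their discs.

**Lemma 6.** For a colliding jet field and $0\le t\le1$, the only failure of injectivity of $\eta^0(t)$ on $\overline{\mathbb H}$ is $\eta^0(x_+,1)=\eta^0(x_-,1)$. Near this point, for $t$ near $1$, the images of neighbourhoods of $x_+$ and $x_-$ are
$$\{X_1\ge\varphi_+(X_2,X_3,t)\}\quad\text{and}\quad\{X_1\le\varphi_-(X_2,X_3,t)\},$$
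where $\pm D^2\varphi_\pm>0$ and $\partial_t(\varphi_+-\varphi_-)<0$.

*Proof.* On each $O_j$ the map translates every line of family $j$ along itself, so it is injective there. The wedge $\{|x_1|\le-x_3\}$ is mapped bijectively to itself. The images of $O_\pm$ miss this wedge, since $\ell_\pm$ is preserved.

On $O_+$ we have $\eta^0_1=y_1-x_3-tV\ge0$, with equality only at $(x_+,1)$. The mirror statement holds on $O_-$. This proves the first claim.

In the linear coordinates $(y,\sigma)\mapsto(y,0)+\sigma d_+$, the image near $x_+$ is $\{\sigma\le tV(y)\}$. Its boundary has positive curvatures, and at $t=1$ it is tangent to $\{X_1=0\}$. Finally, $U_1(x_\pm)=\mp y_1^*$. ∎

## 4. Restoring the Taylor sign

In this section $\nabla$, $\operatorname{div}$ and $\Delta$ refer to $\eta^0$, and $0\le t\le2$. Since $(D\eta^0)^{-1}=I-tS$,
$$\nabla U=S,\qquad\partial_t\nabla w=\nabla w_t-(\nabla w)S,\qquad\operatorname{div}(Sw)=\operatorname{tr}(S\nabla w).\tag{5}$$

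For a divergence-free $w_0\in C_c^\infty(\overline{\mathbb H})$, consider
$$w_t+Sw+\nabla\rho=0,\qquad-\Delta\rho=2\operatorname{div}(Sw),\qquad\rho|_{\partial\mathbb H}=tU_3,\qquad w(0)=w_0.\tag{6}$$
The boundary datum has compact support, and $\rho$ is the solution that differs from a compactly supported extension of it by an element of $\dot H_0^1$. By (2), problem (6) is an affine ordinary differential equation in each $H^m$, with coefficients smooth in $t$.

Define $\zeta$ by $\zeta_t=w+S\zeta$ and $\zeta(0)=0$. From (5), $\partial_t\operatorname{div}w=0$ and $\partial_t\operatorname{div}\zeta=\operatorname{div}w$. Using $S^2=0$ we get
$$\operatorname{div}\zeta=0,\qquad(I+tS)^T\zeta_{tt}+D\rho=0.\tag{7}$$

There is $\gamma\in(0,1/6]$ such that, for all $i,m$ and $M\ge1$,
$$\|\partial_t^i(\zeta,D\rho)\|_{H^m(|x|>M)}+\big\||x|^{-1}\partial_t^i\rho\big\|_{L^2(|x|>M)}\lesssim_{i,m}M^{-\gamma}.\tag{8}$$
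To see this, test $\Delta r=\operatorname{div}B$, where $r\in\dot H^1_0$, with $\mu^2r$, where $\mu=\min(\langle x\rangle,n)^{2\gamma}$. For small $\gamma$, Hardy's inequality absorbs the terms containing $D\mu$. This gives
$$\|\mu Dr\|_0+\|\mu r/|x|\|_0\lesssim\|\mu B\|_0$$
uniformly in $n$. So (6) is also a smooth ordinary differential equation in $L^2(\langle x\rangle^{4\gamma}dx)$. Interpolation with the unweighted Sobolev bounds proves (8).

Under a weak gravity $\delta$, the first-order pressure will be $\delta(-x_3-tU_3+\rho)$. Its Taylor coefficient is $\delta\mathfrak a$, where
$$\mathfrak a=1+t\,\partial_3U_3-\partial_3\rho\quad\text{on }\partial\mathbb H.$$

**Proposition 7.** There are a colliding jet field $U$ and a divergence-free $w_0\in C_c^\infty(\overline{\mathbb H})$ such that $\mathfrak a\ge1/4$ on $\partial\mathbb H\times[0,2]$.

*Proof.* By (5), the function $F=2\operatorname{div}(Sw)$ solves the closed system
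$$F_t=-2\operatorname{div}(S\nabla\rho),\qquad-\Delta\rho=F,\qquad\rho|_{\partial\mathbb H}=tU_3.\tag{9}$$
Let $X$ be the space with norm $\|F\|_*+\|F\|_{L^4}$. By (2), system (9) is an affine ordinary differential equation in $X$, and $D\rho\in C([0,2];W^{1,4})$. Since $W^{1,4}\subset C_0$, the function $\mathfrak a$ depends continuously, in the supremum norm, on $F(0)\in X$.

We first find a good value of $F(0)$, and then realize it approximately by a velocity. In Steps 1 and 2, $U$ consists of the main jets only.

*Step 1: zero initial source.* Let $\mathfrak a^0$ correspond to $F(0)=0$. It is bounded and tends to $1$ at spatial infinity, uniformly in $t$. Thus $\mathfrak a^0\ge3/4$ outside a fixed compact subset of $\partial\mathbb H$.

*Step 2: a boundary layer.* Put $\nu=\nabla x_3=(I-tS^T)e_3$. Then $|\nu|\simeq1$ and $\partial_t|\nu|^2=-2\nu\cdot S\nu$. Choose $b_0\in C_c^\infty(\mathbb R^2)$, $b_0\geq0$, such that
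$$b=b_0(x_1,x_2)\,|\nu|^{-4}$$
satisfies $\mathfrak a^0+b\ge3/4$ on $\partial\mathbb H\times[0,2]$.

Choose $\beta\in C_c^\infty((-1,0])$ with $\beta(0)=0$ and $\beta'(0)=-1$, and set
$$\rho_\sigma=\sigma b\,\beta(x_3/\sigma),\qquad F_\sigma=-\Delta\rho_\sigma.$$
On the boundary, $\rho_\sigma=0$ and $-\partial_3\rho_\sigma=b$. As $\sigma\to0$,
$$\partial_tF_\sigma+2\operatorname{div}(S\nabla\rho_\sigma)=\sigma^{-1}\beta''(x_3/\sigma)\big[-\partial_t(|\nu|^2b)+2(\nu\cdot S\nu)b\big]+O(1).$$
The bracket equals $-|\nu|^{-2}\partial_t(|\nu|^4b)=0$. The remainder is supported in a set of measure $O(\sigma)$, so its $X$ norm is $O(\sigma^{1/4})$.

By Gronwall's inequality, the solution of (9) with initial value $F_*:=F_\sigma(0)$ has
$$\mathfrak a=\mathfrak a^0+b+O(\sigma^{1/4})$$
uniformly on $\partial\mathbb H\times[0,2]$. Fix $\sigma$ so that $\mathfrak a\ge1/2$.

*Step 3: realizing the source.* A source $2\operatorname{tr}(SDw_0)$ vanishes wherever $S=0$, so we add weak jets.

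By Vitali's theorem, each $\Sigma_j$ is covered up to a null set by disjoint closed discs, including the main disc when $j=\pm$. For each disc, let $\mathcal O\subset\mathbb R^3$ be the open set where the gradient of $h(|\ell_jx-c|/r)$ is nonzero. It is a union of lines of direction $d=d_j$, and it has full measure in the tube.

We can therefore approximate $F_*$ in $L^{6/5}\cap L^4$, hence in $X$, by a finite sum of functions belonging to the spaces $C_c^\infty(\mathcal O)$. Each summand can in turn be approximated by $2\partial_d^2\phi$ with $\phi\in C_c^\infty(\mathcal O)$. Indeed, integrate twice along the lines and cut off at distance $n$. The error is $O(1/n)$ on a set of measure $O(n)$, so it tends to zero in $L^{6/5}\cap L^4$.

Fix such a finite sum $F_{**}=\sum_i2\partial_{d_i}^2\phi_i$ for which (9) gives $\mathfrak a\ge3/8$. On each disc used, other than the main discs, place a jet of amplitude $\kappa$. This changes the operators in (9) by $O(\kappa)$ in norm, and changes the boundary datum by $\kappa$ times a fixed test function. Fix $\kappa>0$ so small that the new jet field is colliding and the initial value $F_{**}$ still gives $\mathfrak a\ge1/4$.

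Let $V_id_i$ be the jet corresponding to $\phi_i$. The field $m_i=DV_i/|DV_i|^2$ is smooth on the corresponding set $\mathcal O$ and constant along $d_i$. Define, on $\overline{\mathbb H}$,
$$w_0=\sum_i\big[(\partial_{d_i}\phi_i)\,m_i-\operatorname{Div}(\phi_im_i)\,d_i\big].$$
This field is smooth, compactly supported and divergence free. Since $d_i\cdot DV_i=0$ and the tubes are disjoint in $\overline{\mathbb H}$,
$$2\operatorname{tr}(SDw_0)=\sum_i2\partial_{d_i}^2\phi_i=F_{**}.\qquad∎$$

## 5. Proof of Theorem 1

Fix $U,w_0,\zeta,\rho,\gamma$ as in §4. Choose coordinates so that $x_0=0$ and, near $0$, $\Omega=\{x_3<\psi(x')\}$, where $x'=(x_1,x_2)$, $\psi(0)=0$ and $D\psi(0)=0$.

Let $(\bar\eta,\bar q)$ be the solution with datum $u_0$, and let $a_0>0$ be its Taylor coefficient at $(0,0)$. Fix $n\ge10$ with $n(1/2-\alpha)>1$ and $n(2-s)>3$. For small $\delta$ put
$$M=\delta^{-2/\gamma},\qquad L=M^n,\qquad\Lambda=(a_0L/\delta)^{1/2}.$$
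The rescaled pair
$$\eta^b=L\,\bar\eta(x/L,t/\Lambda),\qquad q^b=(L/\Lambda)^2\,\bar q(x/L,t/\Lambda)$$
solves (1) on $\Omega_L\times[0,2]$. Since $Dq^b=(\delta/a_0)D\bar q(x/L,t/\Lambda)$, it satisfies assumptions 1 and 2 of Lemma 5.

### Truncation

Each jet profile is radial with mean zero. So $U=D\times\Psi$, where $\Psi$ is smooth, supported in the tubes, and constant along each tube.

Let $\chi_M=\chi(x/M)$, where $0\le\chi\le1$, $\chi=1$ on $B_1$, and $\chi\in C_c^\infty(B_2)$. On $\mathbb H$ define
$$U_M=D\times(\chi_M\Psi),\qquad Y=tU_M+\delta\chi_M\zeta,\qquad\Pi=\delta\big(\chi_M\rho-t(U_M)_3\big).$$
For large $M$ we have $U_M=U$ near $\partial\mathbb H$ and $\Pi=0$ on $\partial\mathbb H$. Also $Y_t(0)=U_M+\delta w_0$ is divergence free.

Let $f^\flat,j^\flat$ be the residuals of the pair
$$\big(x+\tfrac12\delta t^2e_3+Y,\ \ -\delta x_3+\Pi\big).$$
We claim that they satisfy assumption 3 of Lemma 5 on $\mathbb H$. By (7),
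$$f^\flat=\delta^2\big[D(\chi_M\zeta_3)+\chi_MD(\chi_M\zeta)^T\zeta_{tt}\big]+\delta\big[\rho D\chi_M+t\chi_M(DU_M-S)^T\zeta_{tt}\big].$$
The second bracket is supported in $|x|\ge M$, so (8) applies to it.

Next, with $P=I+tDU_M$,
$$j^\flat=(\det P-1)+\delta\operatorname{Div}\big(\operatorname{adj}(P)\chi_M\zeta-(I-tS)\zeta\big)+O\big(\delta^2|D(\chi_M\zeta)|^2\big).$$
Here we used Piola's identity and $\operatorname{div}\zeta=0$. The three terms are estimated as follows.

- Since $\det(I+t\chi_MS)=1$, the first term and its derivatives are $O(1/M)$ on a set of measure $O(M)$. Its $H^m\cap L^{6/5}$ norm is $O(M^{-1/6})=O(\delta^2)$.
- The field under the divergence vanishes for $|x|\le M$. By (8), it is $O(M^{-\gamma})=O(\delta^2)$ in every $H^m$.
- The last term is $O(\delta^2)$ in $H^m\cap L^{6/5}$.

Time derivatives obey the same bounds. This proves the claim.

### Gluing

The volume-preserving map $\Phi(x)=(x',x_3-L\psi(x'/L))$ flattens $\Omega_L\cap B_{6M}$. Define
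$$\tilde\eta=\eta^b+(D\Phi)^{-1}\,Y\circ\Phi,\qquad\tilde q=q^b+\Pi\circ\Phi,$$
extending the added terms by zero outside $B_{3M}$. The initial velocity is divergence free by Piola's identity.

On $\Omega_L\cap B_{6M}$, the quantities
$$D\Phi-I,\qquad D\eta^b-I,\qquad\eta^b_{tt}-\delta e_3,\qquad Dq^b+\delta e_3$$
and all their derivatives are $O(ML^{-1/2})$. The residuals of $(\tilde\eta,\tilde q)$ vanish outside $B_{3M}$. Inside, they differ from $f^\flat\circ\Phi$ and $j^\flat\circ\Phi$ by $O(M^4L^{-1/2})=O(\delta^2)$ in $H^m\cap L^{6/5}$, and so do their time derivatives.

Moreover $\|\partial_t^ij^\flat\circ\Phi\|_*\lesssim\|\partial_t^ij^\flat\|_*$, because multiplication by $\chi_{3M}$ is uniformly bounded on $\dot H^1_0$ by Hardy's inequality. Thus assumption 3 of Lemma 5 holds. Assumption 1 follows, since $Y$ and $\Pi$ are bounded with all derivatives and $\det D\tilde\eta\to1$ uniformly.

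Outside $B_{3M}$, $\tilde a$ is the background Taylor coefficient. Inside,
$$\tilde a=\delta\big(\chi_M\mathfrak a+1-\chi_M\big)\circ\Phi+o(\delta)\ge\delta/8.$$
Also $|\tilde a_t|\lesssim\delta$. So Lemma 5 applies. Let $\eta$ be the resulting solution on $[0,T_\delta]$.

### The first contact

By (3),
$$\eta(\Phi^{-1}x,t)-\eta^b(0,t)-\eta^0(x,t)\longrightarrow0\tag{10}$$
in $C^2$ on compact subsets of $\overline{\mathbb H}$, uniformly for $t\le T_\delta$. The same holds for its time derivative.

By Lemma 6, the two pieces of $\eta^0$ overlap in an open set just after $t=1$. Such an overlap persists under (10), so $\limsup_{\delta\to0}T_\delta\le1$. By Lemma 5, for small $\delta$ there are points $z_\delta\ne z'_\delta$ with the same image at time $T_\delta$.

Consider any such pairs along a sequence $\delta\to0$. The map $\eta^b$ is uniformly bi-Lipschitz and $\eta-\eta^b$ is bounded, so $|z_\delta-z_\delta'|\le C$. Furthermore,
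$$D\eta=I+t(\chi_MS)\circ\Phi+o(1)$$
uniformly, where the middle term is zero outside $B_{3M}$.

Suppose $|z_\delta|\to\infty$ along a subsequence. If $|z_\delta|\ge3M$, then $D\eta=I+o(1)$ within any fixed distance of $z_\delta$, which excludes a collision. Otherwise, note that tubes of different families diverge, so at most one family $j$ meets $\overline{\mathbb H}\cap B(\Phi z_\delta,2C)$. On this convex set, $\eta\circ\Phi^{-1}$ differs by a map with gradient $o(1)$ from a shear
$$x\mapsto x+c\,V(\ell_jx)\,d_j,\qquad|c|\le2,$$
where $V$ is the total profile of family $j$. These shears are uniformly bi-Lipschitz, which again excludes a collision.

The pairs are therefore bounded. Any limiting pair consists of distinct points, because $\eta^0$ is a local diffeomorphism and (10) holds in $C^1$. Lemma 6 now shows that $T_\delta\to1$ and that every colliding pair tends to $\{x_+,x_-\}$.

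By (10), the two pieces near the contact are still bounded by graphs $\varphi_\pm^\delta$, with
$$\pm D^2\varphi^\delta_\pm>0,\qquad\partial_t(\varphi_+^\delta-\varphi_-^\delta)<0.$$
Injectivity before $T_\delta$ gives $\varphi_+^\delta-\varphi_-^\delta\ge0$ at time $T_\delta$. This difference is strictly convex, so it vanishes at exactly one point. The solution splashes.

### Returning to the original variables

The initial velocity on $\Omega$ is $u_0+u_1$, where
$$u_1(x)=\frac\Lambda L\Big[(D\Phi)^{-1}(U_M+\delta w_0)\circ\Phi\Big](Lx).$$
It is supported in $B_{3M/L}$. Since $\Lambda/L\lesssim ML^{-1/2}$,
$$\|u_1\|_{C^\alpha}\lesssim ML^{\alpha-1/2}\to0,\qquad\|u_1\|_{H^s}\lesssim M^3L^{s-2}\to0.$$
The splash time is $T_\delta/\Lambda\to0$, and the splash point tends to $x_0$. Taking $\delta$ small proves Theorem 1. ∎

## 6. Proof of Theorem 3

The notation in this section is independent of the preceding ones. We construct a trough of width about $\varepsilon^2$ whose walls meet within time $O(\varepsilon^{8/5})$. We show that its sharply curved bottom stays regular for the longer time $c\,\varepsilon^{3/2}$. The latter scale is the one suggested by the scale-invariant energy of [1].

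### Conformal variables

We use Dyachenko's variables [12]. Let $Z(\alpha,t)$ map the lower half-plane to the fluid, with $Z-\alpha$ bounded and $2\pi$-periodic. Put $R=1/Z_\alpha$, and let $V$ be the conjugate velocity composed with $Z$. Both are holomorphic, and $(R,V)\to(1,0)$ at infinite depth.

Let $P$ multiply $e^{ik\alpha}$ by $1$, $\frac12$, $0$ for $k<0$, $k=0$, $k>0$ respectively. Set
$$U=P(V\bar R-\bar VR),\qquad B=P|V|^2.$$
The equations are
$$R_t=U_\alpha R-UR_\alpha,\qquad V_t=-UV_\alpha-RB_\alpha+ig(1-R),\qquad Z_t=-UZ_\alpha.\tag{11}$$

A solution with $Z$ injective is a water wave. Indeed, $\operatorname{Re}Pf=f/2$ for real $f$. So $b=U+\bar VR$ is real on the boundary, and
$$Z_t+bZ_\alpha=\bar V,\tag{12}$$
which is the kinematic condition. The equation for $V$ is Euler's equation with pressure $\operatorname{Re}B-g\operatorname{Im}\alpha-|V|^2/2$, and this pressure vanishes on the boundary.

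We take $R$ with real and $V$ with imaginary Fourier coefficients. This class is preserved by (11), and corresponds to the symmetry $Z(-\alpha)=-\overline{Z(\alpha)}$ for real $\alpha$.

### Initial data

Put $w=e^{-i\alpha}$ and $s=1-w$. For small $\varepsilon>0$ define
$$Z_\alpha(\alpha,0)=m\Big(s(2+s)+\frac{2\varepsilon^2}{\varepsilon+s}\Big),\qquad Z(0,0)=0,\qquad V_0=isw,$$
where $m=(3+2\varepsilon^2/(1+\varepsilon))^{-1}$. For real $\alpha$,
$$s(2+s)=2(1-\cos\alpha)^2+2i\sin\alpha\,(2-\cos\alpha),\qquad\operatorname{Re}V_0=\sin\alpha-\sin2\alpha.$$
Since $\operatorname{Re}(\varepsilon+s)\ge\varepsilon$ and $\operatorname{Im}s=\sin\alpha$, we obtain at $t=0$
$$\operatorname{Re}Z_\alpha>0,\qquad\operatorname{Im}Z_\alpha\ge0,\qquad|Z_\alpha|\lesssim\varepsilon+\alpha\qquad(0\le\alpha\le\pi).\tag{13}$$
In particular, the initial surface is a graph. Writing $Z=x+iy$, we also have
$$x_\alpha(\alpha,0)\gtrsim\varepsilon\ \text{ on }[0,\varepsilon],\qquad x(\alpha,0)\lesssim\alpha^5+\varepsilon^2\ \text{ on }[0,\pi].\tag{14}$$

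### A uniform existence time

For $0<\sigma\le1/4$ define
$$|f|_\sigma=\sum_k|\hat f(k)|e^{\sigma\varepsilon|k|},\qquad\|f\|_\sigma=\varepsilon|f|_\sigma+|sf|_\sigma.$$
The following facts hold uniformly in $\varepsilon$.

- The norm $|\cdot|_\sigma$ is an algebra norm, and $\|fh\|_\sigma\le|f|_\sigma\|h\|_\sigma$. Also $\varepsilon|f|_\sigma\le\|f\|_\sigma\lesssim|f|_\sigma$.
- Conjugation is bounded in both norms, because $\bar s=-s/w$.
- $P$ is bounded in both norms. Indeed, $[P,s]f$ involves only $\hat f(0)$ and $\hat f(1)$. These are at most $|sf|_\sigma$, by telescoping $\widehat{sf}(k)=\hat f(k)-\hat f(k+1)$.
- In both scales, $\varepsilon\partial_\alpha$ maps index $\sigma$ to index $\sigma'<\sigma$ with norm at most $C/(\sigma-\sigma')$. For the second scale, use $sf_\alpha=(sf)_\alpha-s_\alpha f$.

We claim that $R_0=R(\cdot,0)$ satisfies $\|R_0\|_{1/4}\lesssim1$. We have
$$R_0=\frac{\varepsilon+s}{m\,p(s)},\qquad p(s)=s(2+s)(\varepsilon+s)+2\varepsilon^2.$$
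The roots of $p$ are $s_\pm=\varepsilon e^{\pm2\pi i/3}+O(\varepsilon^2)$ and $s_3=-2+O(\varepsilon)$. Since $|p'(s_\pm)|\simeq\varepsilon$, all three residues of $R_0$ are bounded.

Now $|1-s_\pm|\ge1+\varepsilon/3$, so a geometric series in $w$ gives $|(s-s_\pm)^{-1}|_{1/4}\lesssim1/\varepsilon$. Together with
$$\frac{s}{s-s_\pm}=1+\frac{s_\pm}{s-s_\pm},$$
this bounds $\|(s-s_\pm)^{-1}\|_{1/4}$. The fraction $(s-s_3)^{-1}$ is already bounded in $|\cdot|_{1/4}$. The claim follows.

Set $t=\varepsilon^{3/2}\tau$ and $V=V_0+\varepsilon^{3/2}W$. Both $V_0$ and $\bar V_0$ equal $s$ times a trigonometric monomial. So, when $\|R\|_\sigma+\|W\|_\sigma\lesssim1$,
$$\|U\|_\sigma\lesssim1,\qquad|U|_\sigma\lesssim1+\varepsilon^{3/2}\varepsilon^{-2}\lesssim\varepsilon^{-1/2}.$$
Likewise $B_1=B-P|V_0|^2$ satisfies
$$|B_1|_\sigma\lesssim\varepsilon^{3/2}+\varepsilon^3\varepsilon^{-2}\lesssim\varepsilon.$$
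These expressions are polynomial in $R,W$ and their conjugates, so the corresponding Lipschitz bounds hold as well. System (11) becomes
$$
\begin{aligned}
R_\tau&=R\,\varepsilon\partial_\alpha(\varepsilon^{1/2}U)-(\varepsilon^{1/2}U)\,\varepsilon\partial_\alpha R,\\
W_\tau&=-U\partial_\alpha V_0-(\varepsilon^{1/2}U)\,\varepsilon\partial_\alpha W-R\,\partial_\alpha P|V_0|^2-R\,\varepsilon\partial_\alpha(B_1/\varepsilon)+ig(1-R).
\end{aligned}
$$
On bounded sets, the right side maps $\|\cdot\|_\sigma$ to $\|\cdot\|_{\sigma'}$ with size and Lipschitz constant at most $C/(\sigma-\sigma')$, where $C$ is independent of $\varepsilon$.

These are the hypotheses of the Nirenberg–Nishida abstract Cauchy–Kovalevskaya theorem [18]. For bounded data of index $\sigma_0$, that theorem gives a unique bounded solution of index $\sigma$ for $|\tau|<c(\sigma_0-\sigma)$, where $c$ depends only on the bounds. Its fixed-point proof also gives continuous dependence on the data. Thus, for $|\tau|\le\tau_0$ with $\tau_0$ independent of $\varepsilon$,
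$$\|R-R_0\|_{1/8}+\|W\|_{1/8}\lesssim|\tau|.$$

Let $t_1=C_1\varepsilon^{8/5}$, with $C_1$ to be fixed below. For $t\le t_1$ we have $\tau=O(\varepsilon^{1/10})$. Use (13) and the pointwise bound $(\varepsilon+|s|)|f|\le\|f\|_\sigma$. Uniformly for $0\le\alpha\le\pi$ and $0\le t\le t_1$, as $\varepsilon\to0$,
$$\frac R{R_0}=1+o(1),\qquad|V-V_0|\lesssim\frac{t}{\varepsilon+\alpha},\qquad|b|\lesssim\varepsilon^{-1/2}.\tag{15}$$
By the maximum principle, the first estimate holds throughout the lower half-plane, so $R$ has no zeros there. Integrating $Z_t=-U/R$ recovers $Z$, with
$$Z_\alpha(\alpha,t)=(1+o(1))\,Z_\alpha(\alpha,0).$$

### The walls meet

Symmetry gives $x(0,t)=0$ and $x(\pi,t)=\pi$. By (13)–(15), for $t\le t_1$,
$$(x+y)_\alpha>0\ \text{on }[0,\pi],\qquad x_\alpha>0\ \text{on }[0,\varepsilon]\cup[\tfrac12,\pi],\qquad x<\pi\ \text{on }[0,\pi).\tag{16}$$
Also $x>0$ on $[\frac12,\pi]$. By (16) the half-period curve is simple. By symmetry, the whole surface is simple as long as $x>0$ on $(0,\pi]$. In that case $Z$ is injective on the closed half-plane, by the argument principle.

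By (12), surface particles satisfy $\dot\alpha=b$ and $\dot x=\operatorname{Re}V$. Up to time $t_1$, their $\alpha$-coordinate changes by $O(\varepsilon^{11/10})=o(\varepsilon)$.

A particle found in $[\varepsilon,\varepsilon^{1/2}]$ therefore started with $x\gtrsim\varepsilon^2$, by (14). By (15), its horizontal displacement is
$$O\big(\varepsilon^{8/5}(\varepsilon^{1/2}+\varepsilon^{3/5})\big)=o(\varepsilon^2).$$
Thus $x>0$ on $(0,\varepsilon^{1/2}]$ for all $t\le t_1$. On the remaining interval, (15) gives
$$\operatorname{Re}V\le-\alpha/2\qquad(\varepsilon^{1/2}\le\alpha\le\tfrac12).\tag{17}$$

The particle starting at $\alpha=\varepsilon^{2/5}$ has initial position $x\le C\varepsilon^2$ by (14), and velocity $\dot x\le-\varepsilon^{2/5}/3$. Fix $C_1>3C$, and then fix $\varepsilon$ small. This particle reaches $x=0$ before time $t_1$.

Let $T\in(0,t_1)$ be the first time at which $x$ vanishes somewhere in $(0,\pi]$. Its zero set $\mathcal C$ at that time is a compact subset of $(\varepsilon^{1/2},\frac12)$. On $\mathcal C$ we have $x_\alpha=0$, so (12) and (17) give
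$$x_t=\operatorname{Re}V<0\quad\text{on }\mathcal C\times\{T\}.\tag{18}$$

### Making the contact point unique

We perturb the final state and solve backward in time, as in [3]. Choose $\alpha_*\in\mathcal C$ and put
$$H=2P\big[\sin\alpha\,(\cos\alpha-\cos\alpha_*)^2\big].$$
On $(0,\pi)$, $\operatorname{Re}H$ is positive except at $\alpha_*$, where it vanishes.

For small $\mu>0$, solve (11) backward from $(Z(T)+\mu H,\,V(T))$. These data have the required symmetry, and
$$R^\mu(T)=\frac{R(T)}{1+\mu R(T)H_\alpha}\longrightarrow R(T)\quad\text{in }\|\cdot\|_{1/8}\text{ as }\mu\to0.$$
Since $T/\varepsilon^{3/2}$ is small, the same existence theorem gives an analytic solution $Z^\mu$ on all of $[0,T]$. Moreover, $Z^\mu\to Z$ in $C^1$, jointly in $(\alpha,t)$.

For small $\mu$, the initial surface is still a graph, $Z^\mu_\alpha$ has no zeros, and (16) persists. At time $T$, the function $x^\mu$ is positive on $(0,\pi]$ except for a zero at $\alpha_*$.

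By (18), $x^\mu_t<0$ on a fixed product neighbourhood of $\mathcal C\times\{T\}$. There, $x^\mu(\alpha,t)>x^\mu(\alpha,T)\ge0$ for $t<T$. Outside that neighbourhood, $x/\alpha$ has a positive lower bound on $(0,\pi]\times[0,T]$, and this persists for small $\mu$.

The surface is therefore embedded for $t<T$. At time $T$, its only self-intersection in a period is $Z^\mu(\alpha_*)=Z^\mu(-\alpha_*)$.

Finally, $x^\mu(\cdot,T)$ vanishes at $0$ and $\alpha_*$ and is positive between them. Hence $x^\mu_\alpha<0$ somewhere at time $T$, and also at slightly earlier times. The wave turns over before it splashes. ∎
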